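\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\bD}{\mathbf D}
\newcommand{\pin}{\operatorname{Pin}}
\newcommand{\SWF}{\operatorname{SWF}}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
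\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{An integral lift of the Rokhlin homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Rokhlin homomorphism on the three-dimensional homology cobordism group is the mod 2 reduction of a homomorphism to $\Z$, solving a problem of Manolescu. The homomorphism comes from the mod 2 K-theory of the $\pin(2)$-equivariant Seiberg-Witten Floer spectrum. As a consequence, a high-dimensional topological manifold, compact or not, can be triangulated exactly when its Kirby-Siebenmann class has an integral lift.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $\Theta$ be the homology cobordism group of oriented integral homology 3-spheres, and let $\mu:\Theta\to\Z/2$ be the Rokhlin homomorphism. By the work of Galewski-Stern \cite{gs} and Matumoto \cite{mat}, the pair $(\Theta,\mu)$ decides which high-dimensional manifolds can be triangulated. This paper is about lifting $\mu$ to the integers.

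Floer theory provides two kinds of integer invariants of homology cobordism. The first kind comes from $\pin(2)$ symmetry. Manolescu \cite{triang} used the Seiberg-Witten Floer spectrum $\SWF(Y)$ to define a function $\beta:\Theta\to\Z$ with $\beta\equiv\mu\pmod 2$ and $\beta(-Y)=-\beta(Y)$, and thereby disproved the triangulation conjecture. Lin \cite{lin} gave a second construction in monopole Floer homology, and Pandit \cite{pandit}, building on Lidman-Manolescu \cite{lm}, showed that the two $\pin(2)$-equivariant homologies agree. However, $\beta$ is not additive: for $Y=\Sigma(2,3,11)$ one has $\beta(Y)=0$ and $\beta(Y\#Y)=2$ (see \cite{lectures}).

The second kind consists of homomorphisms, such as those of Fr{\o}yshov \cite{fro} and Dai-Hom-Stoffregen-Truong \cite{dhst}. These have not produced a lift of $\mu$. Integral lifts were sought already by Saveliev \cite{sav}, and in \cite{icm} Manolescu singles out the problem of finding a lift which is a homomorphism. We solve this problem.

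\begin{theorem}\label{thm:main}
There is a homomorphism $h:\Theta\to\Z$ such that
\[ h(Y)\equiv\mu(Y)\pmod 2\quad\text{for all }Y,\qquad h(\Sigma(2,3,5))=1.\]
It extends to an invariant $h(Y,\mathfrak s)\in\Q$ of spin rational homology spheres which is additive under connected sum, invariant under spin rational homology cobordism, and congruent to $\beta(Y,\mathfrak s)$ modulo $2\Z$.
\end{theorem}

Thus $\Theta\cong\Z\oplus\ker h$, where the Poincar\'e sphere generates the first summand and $\mu$ vanishes on the second. In particular, every homology sphere with $\mu=1$ has infinite order; Manolescu's theorem excludes order two. Theorem \ref{thm:main} says more than this, since a map to $\Z/2$ may vanish on torsion without lifting to $\Z$ (consider $\Z_{(2)}\to\Z/2$). It eliminates $\Theta$ from the obstruction to triangulability, with no finiteness assumption on the manifold:

\begin{theorem}\label{thm:triang}
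Let $M$ be a topological manifold without boundary, of dimension at least $6$, or at least $5$ if $M$ is closed. Then $M$ is homeomorphic to a simplicial complex if and only if its Kirby-Siebenmann class $\Delta(M)\in H^4(M;\Z/2)$ is the reduction of a class in $H^4(M;\Z)$.
\end{theorem}

The proof of Theorem \ref{thm:main} has four steps.
\begin{enumerate}[(1)]
\item Attach a finite linear-algebraic object, which we call a datum, to the mod 2 K-theory of the Floer spectrum.
\item Split off a distinguished summand of the datum. This summand is a string, that is, it has a basis arranged along a path.
\item Show that for each $b\ge1$, a signed count $\varphi_b$ of certain edges of the path is additive.
\item Show that, for a correction term $\delta_K$ of Fr{\o}yshov type, $h=\delta_K+\sum_b b\varphi_b$ has the parity of $\mu$.
\end{enumerate}

Steps (2) and (3) follow the model of the standard complexes of \cite{dhst}, whose homomorphisms are also signed counts of edges. Equivariant K-theory was previously applied to the Floer spectrum in \cite{kappa}, to bound intersection forms.

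The new ingredients are in steps (1) and (4). In ordinary mod 2 cohomology, the element $j\in\pin(2)$ acts trivially on $H^*(BS^1)$. In mod 2 K-theory it acts on the Euler class by $x\mapsto x+x^2+\cdots$, and so it detects the parity of the exponent in $x^b$. The spectral sequence for $\pin(2)$ then has coefficient ring $\F[Q,U]$, with $d_2U=Q^3+QU^2$. We regard $d_2$ as a connection on a vector bundle over the projective line. Its fiber at the point $U=Q$ supplies the part of the datum which has no counterpart in \cite{dhst}, and the parity statement comes from comparing the connection at $U=Q$ and at $Q=0$. The construction uses the spectrum, and we do not know whether $h$ is determined by the Floer homology of \cite{lin, triang}.

In \S\ref{sec:strings} we develop the linear algebra for steps (2) and (3). In \S\ref{sec:prelim} we recall what is needed from Seiberg-Witten theory. Steps (1) and (4) occupy \S\ref{sec:K} and \S\ref{sec:parity}, and the two theorems are deduced in \S\ref{sec:proof}.

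\section{Strings}\label{sec:strings}
\subsection{Overview}
We define a category of data over $\F=\Z/2$, and attach integers $\varphi_1,\varphi_2,\dots$ to each datum of rank one. Vector spaces and modules over the algebra $A$ below are finite-dimensional, and in this section they are ungraded.

\subsection{Modules and vector bundles}\label{subsec:modules}
Let $A=\F[\omega,\Phi]/(\omega^2,\Phi^2)$ be the Hopf algebra in which $1+\omega$ is group-like and $\Phi$ is primitive. As an algebra it is the group algebra of the Klein four-group, so its indecomposable modules are known \cite[\S4.3]{benson}. We sort them into three families.
\begin{enumerate}[(i)]
\item The \emph{odd blocks} $\Omega^{\pm k}\F$, for $k\ge0$. Such a module has a basis of $2k+1$ vectors, arranged in a zigzag with $k$ $\omega$-edges alternating with $k$ $\Phi$-edges. One end has no $\omega$-edge and spans $H(V,\omega)$. The other has no $\Phi$-edge and spans $H(V,\Phi)$.
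\item The \emph{even blocks} $M_k$, for $k\ge1$, with basis $a_1,b_1,\dots,a_k,b_k$ and
\[\omega a_i=b_i,\qquad \Phi a_i=b_{i+1}\ (i<k),\qquad \Phi a_k=0.\]
Here $H(V,\omega)=0$, and $H(V,\Phi)$ is spanned by the ends $a_k$ and $b_1$.
\item The remaining indecomposables, all of which have $H(V,\Phi)=0$.
\end{enumerate}

For an $A$-module $V$ and $1\le n\le\infty$, consider the complex
\[\cK_n(V)=V\otimes\F[Q,U]/(Q^n),\qquad\text{with differential } Q\omega+U\Phi,\]
graded by polynomial degree. Then $H(\cK_\infty(V))=\Ext_A(\F,V)$. The quotient of this $\F[Q,U]$-module by its torsion submodule defines a vector bundle $\cP(V)$ on $\mathbb P^1$. We use the coordinate $u=U/Q$.

Only odd blocks contribute to $\cP$. For an odd block of dimension $2k+1$, the module $\Ext_A(\F,V)$ agrees in high degrees with a free module on one generator of degree $\pm k$. So $\cP(V)=\cO(\mp k)$, and its fibers at $U=0$ and $Q=0$ are $H(V,\omega)$ and $H(V,\Phi)$. Every map between the line bundles of two odd blocks is induced by a map of $A$-modules, because $\Ext^r_A(\F,\F)$ consists of the stable maps $\Omega^r\F\to\F$.

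The bundle $\cP(V)$ has a natural filtration by slope, whose $k$th term is the sum of the summands $\cO(k')$ with $k'\ge k$. Let $\cP_0$ and $\cP_1$ be its filtered fibers at $u=0$ and $u=1$. Trivializing $\cO(k)$ by $Q^k$ gives a canonical isomorphism
\begin{equation}\label{eq:link}
\gr\cP_1\cong\gr\cP_0 .
\end{equation}

\begin{lemma}\label{lem:kunneth}
The cup product gives an isomorphism $\cP(V)\otimes\cP(V')\cong\cP(V\otimes V')$. It respects the slope filtrations and \eqref{eq:link}.
\end{lemma}
\begin{proof}
We may assume $V$ is indecomposable. For an odd block, use dimension shifting. Otherwise $\Ext_A(V,V)$ is a torsion $\F[Q,U]$-module, hence so is $\Ext_A(\F,V\otimes V')$, and both sides vanish. The last sentence holds for any isomorphism of bundles.
\end{proof}

Suppose that, after extending scalars, a linear map $g:V\to V'$ satisfies $g\omega=\omega g$ and $g\Phi=\lambda\Phi g$ with $\lambda\ne0$. Combined with the substitution $U\mapsto\lambda^{-1}U$, it gives a map of the complexes $\cK_\infty$. The substitution fixes the point $u=0$, so we obtain a filtered map $g_0:\cP_0(V)\to\cP_0(V')$. This construction respects composition. It also respects tensor products, since rescaling $\Phi$ is an automorphism of the Hopf algebra.

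\subsection{Data}
\begin{definition}\label{def:datum}
A \emph{datum} consists of
\begin{enumerate}[(1)]
\item an $A$-module $V$;
\item differentials $\partial_b:V_b\to V_b$ for $b\ge1$, where $V_1=V$, $\partial_1=\Phi$, and $V_{b+1}=H(V_b,\partial_b)$;
\item a vector space $W$ with a finite filtration and a differential $D$, which need not preserve the filtration;
\item an isomorphism $\gr W\cong\gr\cP_0(V)$.
\end{enumerate}
The spaces $V_b$ stabilize to a space $V_\infty$. The \emph{rank} of the datum is $\dim V_\infty$.
\end{definition}

\begin{definition}
Let $\lambda=(\lambda_1,\lambda_2,\dots)$ be a sequence of nonzero elements of an extension field of $\F$. A \emph{morphism of weight $\lambda$} between two data is a pair of linear maps $g:V\to V'$ and $g_W:W\to W'$, defined over that field, such that
\begin{enumerate}[(1)]
\item $g\omega=\omega g$;
\item for $b=1,2,\dots$ in turn, the map induced on $V_b$ satisfies $g\partial_b=\lambda_b\partial_bg$;
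\item $g_W$ is filtered and commutes with $D$, and $\gr g_W=\gr g_0$.
\end{enumerate}
A \emph{morphism} is a morphism over $\F$ of weight $(1,1,\dots)$.
\end{definition}

Data and morphisms form an additive category with finite-dimensional morphism spaces and split idempotents. So the Krull-Schmidt theorem applies. To describe the indecomposables we use the classification of representations of a bunch of chains, in the following form.

\begin{prop}[\cite{nr, bon}; see also \cite{bd}]\label{prop:chains}
Consider finitely many vector spaces, each with two finite filtrations, and call the graded pieces of these filtrations \emph{steps}. Suppose some of the steps are matched in disjoint pairs, with an isomorphism given for each pair. Morphisms are filtered maps commuting with these isomorphisms.

An indecomposable object with a nonzero unmatched step has a basis, adapted to all the filtrations, such that the given isomorphisms take basis vectors to basis vectors and the resulting graph is a path. The two ends of the path lie in unmatched steps.
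\end{prop}

\begin{prop}\label{prop:string}
A datum of rank one has, up to isomorphism, a unique indecomposable summand $S$ of rank one. The spaces $V$ and $W$ of $S$ have bases which together form the vertices of a path. Each edge is given by $\omega$, by some $\partial_b$, by $D$, or by the isomorphism in Definition \ref{def:datum}(4). One end of the path spans $V_\infty$ and the other spans $H(W,D)$. The $\omega$- and $\Phi$-edges decompose $V$ into odd and even blocks.
\end{prop}
\begin{proof}
Uniqueness follows from the Krull-Schmidt theorem. An $A$-module summand of type (iii) contributes neither to $V_2$ nor to $\cP$, so it splits off the datum. We may therefore assume that $V$ is a sum of odd and even blocks. Then $\cP_0=H(V,\omega)$.

Give $V$ two filtrations. The first is
\[0=B_0\subset B_1\subset B_2\subset\dots\subset Z_2\subset Z_1\subset Z_0=V,\qquad V_{b+1}=Z_b/B_b,\]
and $\partial_b$ matches $Z_{b-1}/Z_b$ with $B_b/B_{b-1}$. The second is $\im\omega\subset\ker\omega\subset V$, refined by the slope filtration of $H(V,\omega)$, and $\omega$ matches $V/\ker\omega$ with $\im\omega$.

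The space $W$ also has two filtrations. The first is $\im D\subset\ker D\subset W$, and $D$ matches its outer steps. The second is the given one, whose steps are matched with those of $H(V,\omega)$.

The morphisms of Proposition \ref{prop:chains} are now exactly the morphisms of data. The only unmatched steps are $V_\infty$ and $H(W,D)$. Since $\dim V_\infty=1$, the path of the rank one summand has one end in each.
\end{proof}

We call $S$ the \emph{string} of the datum. The end spanning $V_\infty$ is the \emph{generic vertex}. We direct each $\partial_b$-edge from its source $p$ to its target $y=\partial_bp$.

\begin{definition}
Traverse the string starting from the generic vertex. Let $\varphi_b$ be the number of $\partial_b$-edges crossed from source to target, minus the number crossed from target to source.
\end{definition}

\subsection{Invariance and additivity}
Let $\LL=\F(\lambda_1,\lambda_2,\dots)$ be the field of rational functions in the $\lambda_b$.

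\begin{lemma}\label{lem:weight}
A string $S$ has an automorphism of weight $\lambda$ over $\LL$ which acts by $1$ on $V_\infty$. Every endomorphism of weight $\lambda$ which acts by $1$ on $V_\infty$ acts on $H(W,D)$ by $\prod_b\lambda_b^{\varphi_b}$. In particular, $\varphi_b$ does not depend on the basis.
\end{lemma}
\begin{proof}
Multiply each vertex by a scalar, starting with $1$ at the generic vertex. Give the target of a $\partial_b$-edge $\lambda_b$ times the scalar of its source, and give the two ends of any other edge the same scalar. This defines an automorphism $g$ of weight $\lambda$, which acts on $H(W,D)$ as stated.

If $g'$ is another endomorphism as in the statement, then $g^{-1}g'\in\End(S)\otimes\LL$. The algebra $\End(S)$ is local and finite-dimensional, so it has at most one homomorphism to $\F$. Its actions on the two lines $V_\infty$ and $H(W,D)$ therefore agree. Hence $g^{-1}g'$ acts by $1$ on $H(W,D)$.
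\end{proof}

\begin{lemma}\label{lem:invariance}
If two data of rank one admit morphisms in both directions which are nonzero on $V_\infty$, then their strings are isomorphic.
\end{lemma}
\begin{proof}
Composing with inclusions and projections gives morphisms $S\to S'\to S$ which are nonzero on $V_\infty$. Their composites in either order are not nilpotent, and so they are automorphisms.
\end{proof}

We say that a datum $\bD''$ is a \emph{product} of $\bD$ and $\bD'$ if the following hold.
\begin{enumerate}[(1)]
\item $V''=V\otimes V'$ as $A$-modules.
\item For $b=1,2,\dots$ in turn, $\partial_b''=\partial_b\otimes1+1\otimes\partial'_b$ on $V''_b=V_b\otimes V_b'$.
\item $W''=W\otimes W'$ as filtered spaces, compatibly with Lemma \ref{lem:kunneth} on associated graded spaces, and $D''=D\otimes1+1\otimes D'$.
\end{enumerate}

\begin{prop}\label{prop:additive}
If $\bD''$ is a product of data $\bD,\bD'$ of rank one, then $\varphi_b(\bD'')=\varphi_b(\bD)+\varphi_b(\bD')$.
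\end{prop}
\begin{proof}
The tensor product of endomorphisms of $\bD$ and $\bD'$ of the same weight is an endomorphism of $\bD''$ of that weight; this is checked one page $V_b$ at a time.

First apply this to the projections onto the strings $S$ and $S'$. We obtain a summand $T$ of $\bD''$ for which $V_\infty$ and $H(W,D)$ are both one-dimensional. The string $S''$ of $T$ is the string of $\bD''$, and it carries both of these lines.

Next apply it to the automorphisms of Lemma \ref{lem:weight}, extended by zero. We obtain an endomorphism of $T$ of weight $\lambda$, which acts on the two lines by $1$ and by $\prod_b\lambda_b^{\varphi_b(\bD)+\varphi_b(\bD')}$. Compose it with the inclusion of $S''$ and the projection to $S''$, and use Lemma \ref{lem:weight} again.
\end{proof}

\section{Seiberg-Witten preliminaries}\label{sec:prelim}
Let $G=\pin(2)=S^1\cup jS^1\subset\HH$, and let $\sigma$ be the sign representation of $G/S^1=C_2$.

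\begin{definition}
A \emph{spectrum of type SWF} is a finite $G$-spectrum $X$ with a $G$-map $S^0\to X$ whose cofiber is built from finitely many free cells. A $G$-map $X\to X'$ is \emph{local} if it commutes with the maps from $S^0$, up to a self-equivalence of $S^0$. Two such spectra are \emph{locally equivalent} if there are local maps in both directions.
\end{definition}

Spectra of type SWF are closed under smash product, and $S^{\HH}$ is an example. We also use pairs $(X,n)$ with $n\in\Q$, thought of as $\Sigma^{-n\HH}X$. We identify $(X\wedge S^\HH,n+1)$ with $(X,n)$, and set $(X,n)\wedge(X',n')=(X\wedge X',n+n')$. Two pairs are locally equivalent if they can be written with the same $n$ and with locally equivalent spectra.

For a spin rational homology sphere, the Conley index in \cite{triang} is a finite $G$-complex with $S^1$-fixed set equivalent to $S^{m\sigma}$, and $G$ acts freely away from the fixed set. Desuspending by $m\sigma$ gives a spectrum of type SWF. The following is all that we use from gauge theory.

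\begin{prop}[Manolescu \cite{triang}, Stoffregen \cite{sto1, sto2}]\label{prop:swf}
A spin rational homology sphere $(Y,\mathfrak s)$ determines a pair $\SWF(Y,\mathfrak s)=(X,n)$, whose local equivalence class has the following properties.
\begin{enumerate}[(1)]
\item It is invariant under spin rational homology cobordism.
\item The class of a connected sum is the smash product of the classes of the summands.
\item $\beta(Y,\mathfrak s)\equiv-2n\pmod{2\Z}$. For an integral homology sphere, $2n$ is an integer congruent to $\mu(Y)$ modulo $2$.
\item $\SWF(\Sigma(2,3,5))=(S^0,-\frac12)$.
\end{enumerate}
\end{prop}

\section{The datum of a spectrum}\label{sec:K}
Let $K=KU/2$, with a fixed structure of an associative ($A_\infty$) ring spectrum. We use the Bott class to regard homotopy groups of $K$-modules as $\Z/2$-graded vector spaces over $\F$. Fix a spectrum $X$ of type SWF, and put
\[E=K\wedge X,\qquad V=\pi_*E.\]
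The group $G$ acts on the $K$-module $E$. Only this action will be used, so equivariant maps are understood in the Borel sense.

The space $V$ is a module over $K_*(G)=A$, where $\omega=1+j$ and $\Phi$ is the fundamental class of $S^1$. Since $\pi_*K$ is a graded field, the product $V(X)\otimes V(X')\to V(X\wedge X')$ is an isomorphism of $A$-modules. Commutativity of $K$ is never needed.

\subsection{The circle action}\label{subsec:circle}
We have $\pi_0K^{hS^1}=\F[[x]]$, where $x=L-1$ and $L$ is the tautological line bundle. The group $C=\pi_*E^{hS^1}$ is a finitely generated $\F[[x]]$-module. The element $j$ induces an involution $\iota$ of $C$, which is semilinear with respect to
\begin{equation}\label{eq:iota}
\iota(x)=L^{-1}-1=x+x^2+\cdots .
\end{equation}

The exact couple $C\xrightarrow{x}C\to V$ gives pages $V_b$ and differentials $\partial_b$, with $\partial_1=\Phi$. These are the differentials $d_{2b}v=x^b\partial_bv$ of the homotopy fixed point spectral sequence for $S^1$. In particular they satisfy the Leibniz rule for smash products.

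Free cells contribute only $x$-torsion to $C$. So $C/\text{torsion}$ is free of rank one, and $V_\infty$ is its reduction modulo $x$.

\begin{definition}
The map $S^0\to X$ takes $1\in\F[[x]]$ to $x^d$ times a generator of $C/\text{torsion}$, for some $d\ge0$. We set $\delta_K(X)=d$.
\end{definition}

The product of two generators is a generator, since $V_\infty(X\wedge X')=V_\infty(X)\otimes V_\infty(X')$. Thus $\delta_K$ is additive. The Euler class of $\HH$ is $x\,\iota(x)$, so $\delta_K(S^\HH)=2$. A local map $X\to X'$ takes a generator to $x^{\delta_K(X')-\delta_K(X)}$ times a generator. Hence locally equivalent spectra have the same $\delta_K$, and local maps between them are nonzero on $V_\infty$.

\subsection{The $\pin(2)$-action}\label{subsec:pin}
Give $EG$ the bar filtration. Give the sphere $S(n\sigma)$ its skeletal filtration, with one $C_2$-orbit of cells in each dimension $0,\dots,n-1$. For $1\le n\le\infty$, the product filtration defines a filtered spectrum
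\[\cF_n(E)=F\bigl((S(n\sigma)\times EG)_+,E\bigr)^G .\]
The first page of its spectral sequence is $\Hom_A(C_*(S^{n-1})\otimes\mathrm{Bar}(A),V)$. Let $P$ be the standard free resolution of $\F$ over $\F[\Phi]/(\Phi^2)$, with $\omega$ acting by zero, and fix an $A$-linear quasi-isomorphism $\mathrm{Bar}(A)\to P$. It gives a natural identification
\begin{equation}\label{eq:E2}
E_2(\cF_n(E))=H(\cK_n(V)).
\end{equation}
These groups are $\Z/2$-graded by total degree, with $Q$ odd and $U$ even. The differential $d_2$ is odd and raises the polynomial degree by $2$.

Filtered approximations to the diagonal give pairings of the spectral sequences of $\cF_\infty(K\wedge X)$ and $\cF_n(K\wedge X')$ into that of $\cF_n(K\wedge X\wedge X')$. On $E_2$ they are the cup products, and $d_2$ obeys the Leibniz rule.

The cases $n=1,2$ have simple descriptions. The filtered spectrum $\cF_1(E)=F(EG_+,E)^{S^1}$ is defined for any $K$-module with $S^1$-action, and it filters $E^{hS^1}$. For $E=K$ its spectral sequence collapses at $E_2$, and $x$ represents $U$. For our $E$, the involution $\iota$ is a filtered automorphism of $\cF_1(E)$. Given a filtered map $f:\cF\to\cF'$, let $\Fib(f)$ be the filtered spectrum whose $s$th term is the fiber of $\cF^s\to(\cF')^s\to(\cF')^{s-1}$. Since $S(2\sigma)/C_2$ is a circle with two cells,
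\[\cF_2(E)=\Fib(1-\iota).\]

\begin{lemma}\label{lem:rankone}
Let $w=1+\tau x+\cdots\in\F[[x]]$, regarded as an $S^1$-equivariant automorphism of $K$. For the map $1-w\iota$ on $\cF_1(K)$, the spectral sequence of $\Fib(1-w\iota)$ has $E_2=\F[Q,U]/(Q^2)$ and $d_2U^s=(\tau+s)QU^{s+1}$.
\end{lemma}
\begin{proof}
The class $U^s$ is represented by $x^s$, and $QU^{s+1}$ is the image of $x^{s+1}$ under the boundary map. By \eqref{eq:iota}, we have $(1-w\iota)x^s\equiv(\tau+s)x^{s+1}$ modulo $x^{s+2}$.
\end{proof}

\begin{prop}\label{prop:d2}
In $E_2(\cF_\infty(K))=\F[Q,U]$ we have
\[d_2Q=0,\qquad d_2U=Q^3+QU^2 .\]
For any $X$ and any finite $n$, the long exact sequence associated to
\[0\to\cK_\infty(V)\xrightarrow{Q^n}\cK_\infty(V)\to\cK_n(V)\to0\]
commutes with $d_2$.
\end{prop}
\begin{proof}
The class $Q$ is pulled back from the spectral sequence for the skeleta of $BC_2$, where $d_2=0$ for reasons of parity.

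By parity, $d_2U$ is a combination of $Q^3$ and $QU^2$. Lemma \ref{lem:rankone} with $w=1$ shows that $QU^2$ occurs. To find the other coefficient, form the same spectral sequence for $ku/2$, which maps to those for $K$ and for $H\F$. There $d_2U$ is a combination of $Q^3$ and $v_1QU^2$, where $v_1$ is the Bott class. So the coefficient of $Q^3$ can be computed in ordinary cohomology. Since $H^2(BG;\F)$ is spanned by $Q^2$, the class $U$ must support a differential there, and the only possibility is $d_2U=Q^3$.

For the last statement, use the cofiber sequence of the pair $(S(\infty\sigma),S(n\sigma))$. Its boundary map shifts the filtration by one, so the long exact sequence of $E_2$-pages commutes with $d_2$. The relative term has $E_2=H(Q^n\cK_\infty(V))$. For $X=S^0$ this injects into $\F[Q,U]$, so the relative class $Q^n$ is a $d_2$-cycle. Multiplication by this class identifies the relative term with $H(\cK_\infty(V))$, compatibly with $d_2$.
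\end{proof}

\subsection{The fiber at $U=Q$}\label{subsec:fiber}
The derivation $d_2$ preserves the torsion submodule of $H(\cK_\infty(V))$: if $fm=0$, then $f^2d_2m=d_2(f^2m)=0$. Therefore $\nabla=Q^{-2}d_2$ acts on the sections of $\cP(V)$ over the affine line $Q\ne0$. By Proposition \ref{prop:d2},
\begin{equation}\label{eq:connection}
\nabla^2=0,\qquad \nabla(fm)=(1+u^2)f'(u)\,m+f\,\nabla m .
\end{equation}
The factor $1+u^2$ vanishes at $u=1$. Hence $\nabla$ induces a linear differential $D$ on the fiber $\cP_1$.

\begin{definition}
The datum $\bD(X)$ consists of the $A$-module $V$, the differentials $\partial_b$, the filtered space $W=\cP_1$ with the differential $D$, and the isomorphism \eqref{eq:link}. It has rank one, and we set
\[h(X)=\delta_K(X)+\sum_{b\ge1}b\,\varphi_b(\bD(X)).\]
\end{definition}

\begin{prop}\label{prop:h}
The integer $h(X)$ depends only on the local equivalence class of $X$. Moreover $h(X\wedge X')=h(X)+h(X')$, $h(S^0)=0$, and $h(S^\HH)=2$.
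\end{prop}
\begin{proof}
A $G$-map induces a morphism of data. So invariance follows from \S\ref{subsec:circle} and Lemma \ref{lem:invariance}. By Lemma \ref{lem:kunneth} and the Leibniz rules for $\partial_b$ and $d_2$, the datum $\bD(X\wedge X')$ is a product of $\bD(X)$ and $\bD(X')$. So additivity follows from Proposition \ref{prop:additive}. For the two spheres, $V$ is one-dimensional and there are no $\partial_b$-edges.
\end{proof}

\begin{remark}
Let $X$ be the unreduced suspension of $G$. Then $\delta_K=1$, and $V$ is an odd block with basis $t,y,p$, where $t$ is generic and $\omega t=y=\Phi p$. The string crosses the $\Phi$-edge from target to source, so $\varphi_1=-1$ and $h=0$. The next section shows that the parity of $\delta_K$ is always corrected in this way.
\end{remark}

\section{Parity}\label{sec:parity}
The purpose of this section is to prove the following.

\begin{prop}\label{prop:parity}
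For every spectrum $X$ of type SWF, the integer $h(X)$ is even.
\end{prop}

We will give certain vertices of the string a type in $\F$, and then sum the types in two ways.

\subsection{Adapted bases}
Let $(e,e_W)$ be an idempotent of $\bD(X)$ whose image is the string.

\begin{lemma}\label{lem:adapted}
We may assume that $e_W$ is the map induced by $e$ on $\cP_1$.
\end{lemma}
\begin{proof}
Let $e_1$ be the induced map. The filtered idempotents $e_1$ and $e_W$ agree on $\gr W$. So $e_W=(1+\nu)e_1(1+\nu)^{-1}$ for some $\nu$ which strictly raises the slope.

Decompose $V$ into indecomposable modules, and multiply each matrix entry of $\nu$ by the positive power of $Q$ given by the difference of slopes. This extends $\nu$ to an endomorphism of $\cP$ which vanishes at $Q=0$. By \S\ref{subsec:modules}, it is induced by a nilpotent $A$-module endomorphism $\tilde\nu$ of $V$, with nonzero components only between odd blocks. The map $\tilde\nu$ induces zero on $V_2=H(V,\Phi)$ and on $\gr\cP_0$. Hence $(1+\tilde\nu,\mathrm{id}_W)$ is an automorphism of the datum. Conjugate $(e,e_W)$ by it.
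\end{proof}

Take the basis of $eV$ given by the string. Extend it by a basis of $(1-e)V$ in which the $\partial_b$ take basis vectors to basis vectors, and write $v^*$ for the dual basis. A vertex of the string in $V$ is \emph{long} if it does not lie on a $\Phi$-edge. The long vertices can be listed in two ways:
\begin{itemize}
\item the generic vertex, and the two ends of each $\partial_b$-edge with $b\ge2$;
\item the two ends of each even block, and one end of each odd block.
\end{itemize}

The basis need not be homogeneous for the $\Z/2$-grading. To deal with this, replace $E$ by $E\vee\Sigma E$. Each of its two homotopy groups is a copy of the ungraded space $V$, and the same holds for all the spectral sequences above. Every basis vector now gives two homogeneous basis vectors, and matrix coefficients are unchanged. The string lifts to two disjoint paths, and we use the one whose generic vertex is even. With this convention, we treat the basis as homogeneous until \S\ref{subsec:odd}.

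The basis is realized by a splitting of $K$-modules with $S^1$-action,
\[E\simeq\bigvee_\alpha E_\alpha ,\]
where, up to suspension, $E_\alpha$ is $K$ for a generic vertex and is the cofiber of $x^b:K\to K$ for an edge $\partial_bp=y$. Indeed, for such an edge we can choose a lift $\hat y\in C$ of $y$ such that $x^{b-1}\hat y$ is the boundary of $p$. Then $x^b\hat y=0$, so $\hat y$ extends over the cofiber. Changing the null-homotopy alters the image of the second vertex by an arbitrary class coming from $C$, so we can make this image equal to $p$. The sum of these maps is an isomorphism on $V$, and hence an equivalence.

Write $i_\alpha$ and $p_\alpha$ for the inclusions and projections, $V^\alpha=\pi_*E_\alpha$, and $\iota_\alpha=p_\alpha\iota\, i_\alpha$.

\subsection{Types}
Consider $R(E)=\pi_*F(S(\HH)_+,E)^{S^1}$. This is a module over $\F[x]/(x^2)$, on which $\iota$ acts as a linear involution. The two cells of $S(\HH)/S^1$ and the invariant Euler class $z=x\,\iota(x)$ give exact sequences
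\begin{equation}\label{eq:R}
V\xrightarrow{\Phi}V\xrightarrow{x}R\to V\xrightarrow{\Phi}V,\qquad\qquad 0\to C/zC\to R\to\ker(z|_C)\to0 .
\end{equation}
Both are compatible with $\iota$, which acts on $V$ as $1+\omega$.

Let $v\in V^\alpha$ be a long vertex. Then $R(E_\alpha)$ is free over $\F[x]/(x^2)$ on lifts of the basis vectors of $V^\alpha$. If there are two of these, they have opposite parities. The matrix of $\omega$ on the string has zero diagonal, so a homogeneous lift $\hat v$ satisfies
\[\iota_\alpha\hat v=(1+\tau(v)x)\,\hat v\]
for some $\tau(v)\in\F$. We call $\tau(v)$ the \emph{type} of $v$.

\begin{lemma}\label{lem:towers}
The generic vertex has type $\delta_K(X)$ modulo $2$. If $\partial_bp=y$ is an edge of the string with $b\ge2$, then $\tau(p)+\tau(y)=b$ in $\F$.
\end{lemma}
\begin{proof}
By \eqref{eq:iota}, multiplication by $x^d$ changes the type by $d$. The first statement follows because the image of $1$ under $S^0\to X$ is $\iota$-invariant. For the second, apply the second sequence in \eqref{eq:R} to $E_\alpha$. Here $C=\F[[x]]/(x^b)$ is generated by $\hat y$. The part of $R$ generated by a lift of $y$ is $C/zC$. The part generated by a lift of $p$ maps isomorphically to $\ker z$, which is generated by $x^{b-2}\hat y$.
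\end{proof}

Next we read off the types from $d_2$. Let $v$ be a long vertex whose block $B$ is not $M_1$. If $\omega v\ne0$, there is a vertex $v^+$ with $\Phi v^+=\omega v$. Otherwise put $v^+=0$. Define
\[\xi_s(v)=U^sv+QU^{s-1}v^+ .\]
From the description of the blocks, $H(\cK_2(B))[U^{-1}]$ is free over $\F[Q,U^{\pm1}]/(Q^2)$ on these classes, with one generator for each long vertex of $B$. It is a direct summand of $E_2(\cF_2(E))[U^{-1}]$, by \eqref{eq:E2} and the decomposition of $V$.

\begin{lemma}\label{lem:compare}
For large $s$, the coefficient of $QU\xi_s(v)$ in $d_2\xi_s(v)$ is $\tau(v)+s$.
\end{lemma}
\begin{proof}
Let $v\in V^\alpha$. For $E',E''\in\{E_\alpha,E\}$, let $\cF(E',E'')$ be the result of applying $\Fib$ to the component of $1-\iota$ from $\cF_1(E')$ to $\cF_1(E'')$. As in \eqref{eq:E2}, its $E_2$-page is the cohomology of $V'[U]\oplus QV''[U]$, where $V'=\pi_*E'$ and $V''=\pi_*E''$. The differential is $U\Phi$ plus $Q$ times the corresponding component of $\omega$.

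We first treat $\cF(E_\alpha,E_\alpha)$, for which this differential is zero. We claim that the coefficient of $QU^{s+1}v$ in $d_2(U^sv)$ is $\tau(v)+s$. Ignoring suspensions, use the inclusion $K\to E_\alpha$ if $v$ is generic or a target, and the projection $E_\alpha\to\Sigma K$ if $v$ is a source. In each case the map generates the $\F[[x]]$-module of equivariant maps with that source and target. It therefore intertwines $\iota_\alpha$ with $w\iota$ up to homotopy, for some unit $w$. Applying $R$ shows that $w=1+\tau(v)x+\cdots$. The homotopy preserves the filtration of $\cF_1$, so the resulting map of the spectra $\Fib$ is the evident one on $E_2$. The claim now follows from Lemma \ref{lem:rankone}.

The maps $i_\alpha$ and $p_\alpha$ give a commutative square of filtered spectra
\[\begin{array}{ccc}
\cF(E_\alpha,E)&\longrightarrow&\cF(E,E)=\cF_2(E)\\
\downarrow&&\downarrow\\
\cF(E_\alpha,E_\alpha)&\longrightarrow&\cF(E,E_\alpha).
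\end{array}\]
The class $\xi_s(v)$ comes from the upper left corner. Its image in the lower left corner is $U^sv$, because $v^+$ is zero or lies on a $\Phi$-edge, and so $p_\alpha v^+=0$.

If $v=\omega a$ for a vertex $a$, put $v^-=\Phi a$. This is a vertex because $B\ne M_1$. Otherwise omit $v^-$ from the next formula. On the lower right corner, consider the functional
\[\eta\bigl(U^{s+2}w+QU^{s+1}w'\bigr)=v^*(w')+(v^-)^*(w).\]
It vanishes on coboundaries, since $v^*\omega=(v^-)^*\Phi$ and $v^*\Phi=0$. On the upper right corner, $\eta$ extracts the coefficient of $QU\xi_s(v)$. On the lower left corner it extracts the coefficient of $QU^{s+1}v$, because $v^-$ lies outside $V^\alpha$. The lemma follows from the claim and the naturality of $d_2$.
\end{proof}

\subsection{Even blocks}
\begin{lemma}\label{lem:even}
If $M_k$ is an even block of the string, then $\tau(a_k)+\tau(b_1)=k-1$ in $\F$.
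\end{lemma}
\begin{proof}
Suppose first that $k=1$, and write $a=a_1$ and $b=b_1$. These vertices lie in different summands $V^\alpha$, since the string has no cycles. Choose lifts $\hat a,\hat b\in R(E)$ in those summands. The first sequence in \eqref{eq:R} gives $w,w'\in V$ with
\[(1+\iota)\hat a=\hat b+xw,\qquad(1+\iota)\hat b=xw'.\]
By the definition of type, $a^*(w)=\tau(a)$ and $b^*(w')=\tau(b)$. Since $(1+\iota)^2=0$, we get $x(w'+\omega w)=0$, and so $w'+\omega w\in\im\Phi$. Now apply $b^*$, using $b^*\Phi=0$ and $b^*\omega=a^*$. This gives $\tau(a)=\tau(b)$.

Now let $k\ge2$, and let $n$ be large. In $\cK_\infty(M_k)$ the element
\[\zeta=U^n\sum_{i=1}^kQ^{k-i}U^{i-1}a_i\]
has differential $Q^kU^nb_1$. After inverting $U$, the group $H(\cK_\infty(M_k))$ is free over $\F[Q,U^{\pm1}]/(Q^k)$ on $b_1$, while $H(\cK_k(M_k))$ is free over the same ring on $\zeta$ and $b_1$. The connecting map of Proposition \ref{prop:d2} takes $\zeta$ to $U^nb_1$ and kills $b_1$. It respects the decomposition of $V$ and commutes with $d_2$. Hence the coefficient of $QU\zeta$ in $d_2\zeta$ equals the coefficient of $QU\cdot U^nb_1$ in $d_2(U^nb_1)$.

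Modulo $Q^2$, these two classes become $\xi_{n+k-1}(a_k)$ and $\xi_n(b_1)$. Lemma \ref{lem:compare} gives
\[\tau(a_k)+n+k-1=\tau(b_1)+n. \qedhere\]
\end{proof}

\subsection{Odd blocks}\label{subsec:odd}
We return to the original $E$, with its possibly inhomogeneous basis. Decompose $(1-e)V$ into indecomposables, and index all the odd blocks of $V$ by $i$. Let $I$ be the set of those which lie in the string. For $i\in I$, let the block have dimension $2k_i+1$ and long vertex $v_i$.

\begin{lemma}\label{lem:odd}
We have $\sum_{i\in I}(\tau(v_i)+k_i)=0$ in $\F$.
\end{lemma}
\begin{proof}
Let $m_i$ be the generator associated to the $i$th block in \S\ref{subsec:modules}, and let $s_i$ be its degree, so that $s_i=\pm k_i$ for $i\in I$. The sections $Q^{-s_i}m_i$ form a frame of $\cP$ over the affine line. Let $N(u)$ be the matrix of $\nabla$ in this frame. Since $d_2$ is also defined at $Q=0$, the diagonal coefficient of $d_2m_i$ is a quadratic form
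\[c_iQ^2+c_i'QU+c_i''U^2 .\]
Thus $N_{ii}(u)=c_i+c_i'u+c_i''u^2$, and $N_{ii}'(1)=c_i'$.

For $i\in I$, the class $U^{s-s_i}m_i$ reduces modulo $Q^2$ to $\xi_s(v_i)$. Proposition \ref{prop:d2} and Lemma \ref{lem:compare} give $c_i'+s-s_i=\tau(v_i)+s$, that is, $c'_i=\tau(v_i)+k_i$. By Lemma \ref{lem:adapted}, $e_W$ is the coordinate projection onto the indices in $I$. Therefore
\begin{equation}\label{eq:trace}
\sum_{i\in I}(\tau(v_i)+k_i)=\tr\bigl(e_WN'(1)\bigr).
\end{equation}

We claim that $N'(1)=D+[T,D]$ for some endomorphism $T$ of $W$. This property does not depend on the choice of frame near $u=1$. Indeed, by \eqref{eq:connection}, a change of frame $g(u)$ replaces $N$ by
\[g^{-1}Ng+(1+u^2)g^{-1}g'.\]
The function $1+u^2$ and its derivative both vanish at $u=1$. So $N'(1)$ changes by conjugation and by adding a commutator with $D=N(1)$.

We may therefore use a frame which is homogeneous for the $\Z/2$-grading by total degree; one exists near $u=1$ because homogeneous sections span the fiber. Let $\Pi$ be the diagonal matrix of the parities of this frame. Both $\nabla$ and $u$ are odd, so the entry $N_{il}$ is a function of $u$ of parity $\Pi_{ii}+\Pi_{ll}+1$. This says that
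\[uN'=N+[\Pi,N].\]
Setting $u=1$ proves the claim.

Finally, $e_W$ commutes with $D$. So $\tr(e_W[T,D])=0$, and $\tr(e_WD)=0$ because $(e_WD)^2=0$. Hence \eqref{eq:trace} vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parity}]
Let $n_b$ be the number of $\partial_b$-edges in the string, so that $n_b\equiv\varphi_b\pmod2$. We sum the types of all long vertices. By Lemma \ref{lem:towers}, the sum is
\[\delta_K(X)+\sum_{b\ge2}b\,n_b\pmod 2.\]
An even block $M_k$ has $k-1$ $\Phi$-edges, and an odd block of dimension $2k+1$ has $k$. So by Lemmas \ref{lem:even} and \ref{lem:odd}, the same sum is $n_1$ modulo $2$. Therefore $\delta_K(X)+\sum_{b\ge1}b\,n_b$ is even, and so is $h(X)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:triang}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
For a pair $(X,n)$, set
\[h(X,n)=h(X)-2n .\]
By Proposition \ref{prop:h}, this respects the identification of $(X\wedge S^\HH,n+1)$ with $(X,n)$. It is also invariant under local equivalence and additive under smash product. Define $h(Y,\mathfrak s)=h(\SWF(Y,\mathfrak s))$. Parts (1) and (2) of Proposition \ref{prop:swf} show that this is an additive invariant of spin rational homology cobordism.

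By Proposition \ref{prop:parity}, $h(Y,\mathfrak s)\equiv-2n\pmod{2\Z}$. Part (3) of Proposition \ref{prop:swf} then gives $h(Y,\mathfrak s)\equiv\beta(Y,\mathfrak s)\pmod{2\Z}$. It also shows that for an integral homology sphere, $h(Y)$ is an integer congruent to $\mu(Y)$. Lastly, part (4) gives $h(\Sigma(2,3,5))=h(S^0)+1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triang}]
In the stated dimensions, the theorem of Galewski-Stern and Matumoto \cite{gs, mat} says that $M$ can be triangulated if and only if $\Delta(M)$ lies in the image of
\[\mu_*:H^4(M;\Theta)\to H^4(M;\Z/2).\]
Let $r:\Z\to\Z/2$ be reduction, and let $s:\Z\to\Theta$ take $1$ to the Poincar\'e sphere. Then $r=\mu\circ s$, and $\mu=r\circ h$ by Theorem \ref{thm:main}. Hence $\mu_*$ and $r_*$ have the same image.
\end{proof}

\end{document}
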